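\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\oo}{{\boldsymbol{o}}}
\newcommand{\Stab}{\operatorname{Stab}}

\title{Monotonicity and the Critical State of\\ Activated Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Activated Random Walks, where particles move independently, fall asleep when alone, and wake up when another particle arrives.
We prove that the final configuration is stochastically increasing in the initial active configuration and in the domain.
We deduce that, for every dimension and sleep rate, the stationary laws of the driven-dissipative system converge to a single measure on $\{0,1\}^{\Z^d}$.
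The same measure is the local limit of large point sources, and the limit of the absorbing states of the conservative system as the density increases to its critical value.
\end{abstract}

\section{Introduction}

This paper concerns Activated Random Walks, a system of particles that can be active or sleeping.
Active particles perform independent random walks with jump rate~$1$ and jump kernel $p(\cdot,\cdot)$.
A particle that is alone at its site falls asleep at rate $\lambda\in(0,\infty)$, and then stays in place until another particle arrives and wakes it up.
We ask what the configuration looks like when the activity is over, and whether the answer depends on how the system was driven.

The question comes from the theory of self-organized criticality~\cite{BTW}.
On $\Z^d$ the model can be run in three ways.
The \emph{conservative system} starts from an ergodic field of active particles with density~$\zeta$.
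It fixates for $\zeta<\zeta_c$ and stays active for $\zeta>\zeta_c$.
In the \emph{driven-dissipative system}, particles are added one at a time to a finite set~$V$, the system relaxes between additions, and particles that leave~$V$ are lost.
This Markov chain has a stationary law~$\pi_V$.
In the \emph{point source}, $n$ particles are released at the origin.

Dickman, Mu\~noz, Vespignani and Zapperi~\cite{DMVZ} proposed that driving and dissipation bring a system to the critical state of its conservative version; see~\cite{DRS,Rolla} for the present model.
Levine and Silvestri~\cite{LS} turned this into precise conjectures.
They predict that $\pi_V$ has an infinite-volume limit, that the point source has a local limit, and that the two limits are the same measure, of density~$\zeta_c$.
Such universality is not automatic.
For the deterministic Abelian sandpile the infinite-volume limit exists~\cite{AJ}, but the prediction for the density fails, provably on some graphs and numerically on~$\Z^2$~\cite{FLW}.

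The phase transition was established in~\cite{RS,SiT,ST}, and the bound $\zeta_c<1$ was completed in~\cite{AFG}.
Rolla, Sidoravicius and Zindy~\cite{RSZ} showed that $\zeta_c$ does not depend on the initial law.
On~$\Z$, Hoffman, Johnson and Junge~\cite{HJJ} proved that the three experiments produce the same density, and Forien~\cite{Forien} gave a second proof.
See~\cite{HJJM,JJM} for further work on the stationary state.
Concerning the law of the configuration, Hoffman, Richey and Son~\cite{HRS} showed that on~$\Z$ the local limit of the point source, if it exists, is shift invariant with density~$\zeta_c$.
We are not aware of a proof that either limit exists, for simple random walk in any dimension.

The obstacle is that the standard monotonicity of the model applies to the number of jumps, not to the configuration.
One extra particle may start an avalanche that rearranges the sleeping particles everywhere.
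Compare this with the annihilating system $A+B\to\emptyset$, which Cabezas, Rolla and Sidoravicius~\cite{CRS} studied as a caricature of such lattice gases at the critical density.
There the effect of an extra particle is a single discrepancy, carried by a \emph{tracer} that performs a random walk~\cite{BL,CRS}.
Avalanches seem to rule out anything similar at a finite sleep rate.

We show that a tracer exists nevertheless.
If a particle is added to an active configuration, the two final configurations can be coupled so that the second is the first plus at most one sleeping particle.
It follows that the final configuration is stochastically increasing in the initial active configuration, and also in the jump kernel.
For the total number of particles, the first property was known~\cite[Lemma~7]{Forien} and the second was asked in~\cite[Section~2.5]{Forien}.

Our main result is the existence and universality of the critical state.
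For every $d\geq1$, every $\lambda$, and every irreducible translation-invariant kernel, there is a translation-invariant mixing measure~$\pi$ of density~$\zeta_c$ which is the local limit of
\begin{itemize}
\item the stationary laws $\pi_V$, as $V\uparrow\Z^d$;
\item the final configuration of the point source, as $n\to\infty$;
\item the absorbing states of the conservative system, as $\zeta\uparrow\zeta_c$, uniformly over ergodic initial laws;
\item the final configuration on a large torus, started from uniformly placed particles at density~$\zeta_c$.
\end{itemize}
All these statements concern stabilized configurations.
We do not treat the long-time behavior of the infinite conservative dynamics at $\zeta\geq\zeta_c$.

The results are built up in four steps, with a theorem at the head of each section.
After setting up the graphical construction in Section~\ref{sec:construction}, we construct the tracer in Section~\ref{sec:tracer}.
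One step there uses the weak stabilization of Stauffer and Taggi~\cite{ST}.
Section~\ref{sec:kernels} compares different jump kernels.
Section~\ref{sec:critical} constructs~$\pi$ on an arbitrary infinite graph, and Section~\ref{sec:lattice} identifies it with the critical state of the conservative system on~$\Z^d$.
The use of never-visited sites and re-sampling in that section is adapted from~\cite[Section~4.4]{CRS}.
Routine proofs are collected in Appendix~\ref{sec:appendix}.

\section{Graphical construction}
\label{sec:construction}

We use a version of the site-wise construction of~\cite{DF,RS}.
Let $V$ be a finite set and let $p:V\times V\to[0,1]$ have row sums at most~$1$.
The missing mass $p(x,\partial)$ is the probability of jumping to a sink~$\partial$, where particles disappear.
We call $p$ \emph{dissipative} if a $p$-walk reaches~$\partial$ almost surely from every site.
Write $s=\lambda/(1+\lambda)$.

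For $x\in V$ and $k\in\N_0$, let $B_k(x)$ be Bernoulli with parameter~$s$ and let $J_k(x)\in V\cup\{\partial\}$ have law $p(x,\cdot)$, all independent.
The pair $(B_k(x),J_k(x))$ is an \emph{instruction}, made of a \emph{flag} and a \emph{destination}.
It is in force after $k$ jumps out of~$x$: a particle alone at~$x$ falls asleep if the flag is~$1$, and the next particle to leave~$x$ goes to $J_k(x)$.
Instructions may carry labels that have no effect on the dynamics, provided the labeled instructions at each site are still i.i.d.

A configuration $\xi$ specifies the number $\xi(x)$ of particles at each site, and which of the lone particles are asleep.
At the sites of sleeping particles we reset $B_0(x)$ to~$1$.
A configuration is \emph{active} if no particle is asleep, and $\eta$ always denotes an active configuration.
We write $\xi+\delta_y$ for $\xi$ with an active particle added at~$y$, and set $\delta_\partial=0$.

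An \emph{odometer} is a function $m:V\to\N_0$.
The instructions \emph{below}~$m$ are those indexed by $(x,k)$ with $k<m(x)$.
Once they have been executed, the number of particles at~$x$ is
\[
\xi_m(x)=\xi(x)-m(x)+\sum_{y\in V}\#\{k<m(y):J_k(y)=x\}.
\]
In particular,
\begin{equation}
\label{eq:outside}
m\leq w \ \text{ and }\ m(x)=w(x)
\quad\Longrightarrow\quad
\xi_m(x)\leq\xi_w(x).
\end{equation}
Site $x$ is \emph{unstable} at~$m$ if $\xi_m(x)>B_{m(x)}(x)$, and \emph{stable} otherwise.
To \emph{topple}~$x$ is to increase $m(x)$ by one, and this is \emph{legal} if $x$ is unstable.
An odometer is \emph{reachable} if it is obtained from~$0$ by finitely many legal topplings.
Whether $m$ is reachable depends only on the instructions below~$m$.
A site $z$ is \emph{visited} if $\xi_m(z)\geq1$ for some reachable~$m$.

\begin{lemma}[Least action]
\label{lem:least}
Let $m$ be reachable and let $w$ be any odometer.
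If every $x$ with $m(x)>w(x)$ is stable at~$w$, then $m\leq w$.
If $p$ is dissipative, then almost surely there is a reachable odometer~$u$ at which all sites are stable.
\end{lemma}
\begin{proof}
See Appendix~\ref{sec:appendix}.
\end{proof}

When such a $u$ exists we say that the system \emph{terminates}.
By the lemma, $u$ is then the largest reachable odometer, and every maximal legal sequence ends at~$u$.
Let
\[
\Stab(\xi)=\{x\in V:\xi_u(x)=1\}.
\]
This set has the law of the final set of sleeping particles in the continuous-time dynamics~\cite{RS,Rolla}.
We identify subsets of~$V$ with configurations of sleeping particles.

An \emph{exploration} performs legal topplings one at a time, making its choices from what it has read so far.
It reads each instruction that it executes.
It may also read the flag in force at an occupied site, and if this flag is~$0$ it topples the site at once.

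\begin{lemma}[Restarting]
\label{lem:restart}
Stop an exploration of $\xi$ at a stopping time.
Let $\xi'$ be the current configuration, where a lone particle is asleep if the flag in force at its site is known to be~$1$.
Given what has been read, $\Stab(\xi)$ has the law of the stabilization of~$\xi'$ with new instructions.
\end{lemma}
\begin{proof}
See Appendix~\ref{sec:appendix}.
\end{proof}

For a function $F$ on subsets of~$V$, define the addition operators
\[
A_yF(\sigma)=\E F\big(\Stab(\sigma+\delta_y)\big),
\qquad
\bar A_zF=\sum_{y\in V\cup\{\partial\}}p(z,y)\,A_yF .
\]
Note that $A_\partial F=F$.

\begin{lemma}[Adding a particle]
\label{lem:add}
Let $p$ be dissipative. For every $\xi$ and $y$,
\begin{equation}
\label{eq:abelian}
\E F\big(\Stab(\xi+\delta_y)\big)=\E\, A_yF(\Stab\xi).
\end{equation}
If $z\notin\sigma$, then
\begin{equation}
\label{eq:empty}
A_zF(\sigma)=sF(\sigma\cup\{z\})+(1-s)\bar A_zF(\sigma).
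\end{equation}
If $\xi$ has an active particle at~$z$, then
\begin{equation}
\label{eq:occupied}
\E\, A_zF(\Stab\xi)=\E\,\bar A_zF(\Stab\xi).
\end{equation}
\end{lemma}
\begin{proof}
See Appendix~\ref{sec:appendix}.
\end{proof}

If $\eta\geq1$ on~$V$, then~\eqref{eq:occupied} says that $y\mapsto\E A_yF(\Stab\eta)$ is $p$-harmonic, so it equals its value at~$\partial$.
Hence the law of $\Stab(\eta)$ is the same for all $\eta\geq1$, and it is preserved by adding a particle and stabilizing.
As shown by Levine and Liang~\cite{LL}, this is the stationary law~$\pi_V$ of the driven-dissipative system.

\section{A tracer for the final configuration}
\label{sec:tracer}

The basic coupling is the following.

\begin{theorem}
\label{thm:tracer}
Let $p$ be a dissipative kernel on a finite set~$V$, let $\eta$ be active, and let $y\in V$.
There is a random $X\in V\cup\{\partial\}$, defined together with $\sigma=\Stab(\eta)$, such that $X\notin\sigma$ and
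\[
\sigma\cup\{X\}\ \overset{\mathrm d}{=}\ \Stab(\eta+\delta_y),
\]
with the convention $\sigma\cup\{\partial\}=\sigma$.
\end{theorem}

The two systems are not coupled by giving them the same instructions.
Instead, we send an independent walk from~$y$, which attempts to sleep at sites $z_1,z_2,\dots$.
Its $k$-th attempt is overruled if some legal sequence for~$\eta$ has particles at $z_1,\dots,z_k$, in this order of time.
The walk settles at the first attempt that is not overruled, and it never wakes anyone.

To justify this rule we have to condition on events of the form ``such a legal sequence exists''.
The point of the proof is that this class of events is closed under the conditioning that each attempt requires.

\subsection{Certified events}

Fix $\eta$ and write $\sigma=\Stab(\eta)$.
A \emph{certificate} is a family $W=(W_m)$ of events, indexed by odometers, such that $W_m$ is determined by the instructions below~$m$ and implies that $m$ is reachable.
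It certifies the event
\[
[W]=\bigcup_m W_m .
\]
The \emph{trivial} certificate has $W_0$ equal to the whole probability space and all other $W_m$ empty.
Given $W$ and a site~$z$, define a new certificate $W^z$ by
\[
W^z_m=\{m\text{ is reachable and }\eta_m(z)\geq1\}\cap\bigcup_{m'\leq m}W_{m'} .
\]
Clearly $[W^z]\subseteq[W]$.

\begin{lemma}
\label{lem:key}
For every certificate $W$ and every $z\in V$:
\begin{enumerate}
\item[(i)] on $[W]\setminus[W^z]$ we have $z\notin\sigma$;
\item[(ii)] $\E\big[A_zF(\sigma);[W^z]\big]=\E\big[\bar A_zF(\sigma);[W^z]\big]$ for every~$F$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $[W]$ occurs and $z\in\sigma$, then $W^z_u$ occurs, because every reachable odometer is at most~$u$.
This proves~(i).

For~(ii) we use an exploration that delays the flags at~$z$, as in~\cite{ST}.
Topple unstable sites other than~$z$, and topple~$z$ when it holds at least two particles, until no such move is left.
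If $z$ is now empty, we have reached~$u$.
Otherwise $z$ holds one particle, the flag in force there has not been read, and all other sites are stable.
We call this moment a \emph{pause}.
After a pause we read the flag at~$z$.
If it is~$1$ we have reached~$u$, and if it is~$0$ we topple~$z$ and resume.

We claim that if $m$ is reachable and $\eta_m(z)\geq1$, then $m\leq w$ for the odometer~$w$ at some pause.
If $z\in\sigma$, the exploration ends with a pause and we take $w=u$.
Suppose $z\notin\sigma$.
Since $m\leq u$ and $\eta_m(z)>\eta_u(z)$, property~\eqref{eq:outside} gives $m(z)<u(z)$.
The last toppling at~$z$ in the exploration leaves $z$ empty, so it moves a lone particle and immediately follows a pause.
At this pause $w(z)=u(z)-1\geq m(z)$, and all other sites are stable.
Lemma~\ref{lem:least} gives $m\leq w$, as claimed.

Conversely, the odometer~$w$ at any pause is reachable and has $\eta_w(z)=1$.
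Therefore
\[
[W^z]=\Big\{\text{there is a pause whose odometer $w$ is such that }\textstyle\bigcup_{m'\leq w}W_{m'}\text{ occurs}\Big\}.
\]
At a pause all instructions below~$w$ have been read, so the first such pause is a stopping time.
The configuration $\xi'$ at that time has an active particle at~$z$.
By Lemma~\ref{lem:restart}, given what has been read, $\sigma$ has the law of $\Stab(\xi')$.
Applying~\eqref{eq:occupied} to~$\xi'$ and integrating over $[W^z]$ proves~(ii).
\end{proof}

\subsection{The tracer}

Let $Y_0=y,Y_1,\dots$ be a $p$-walk stopped at~$\partial$.
Mark each time before it reaches~$\partial$ independently with probability~$s$.
The walk and the marks are independent of the instructions.
Call the marked times \emph{attempts}, and let $z_1,z_2,\dots$ be the positions of the walk at these times.
Given a certificate~$W$, set
\[
W^{(0)}=W,\qquad W^{(k)}=\big(W^{(k-1)}\big)^{z_k}.
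\]
On the event $[W]$, let $X=z_k$ for the first $k$ such that $[W^{(k)}]$ fails, and let $X=\partial$ if there is no such~$k$.
By Lemma~\ref{lem:key}(i), $X\notin\sigma$.
We also record that
\begin{equation}
\label{eq:settles}
X\neq\partial\quad\text{if some $z_k$ is not visited by }\eta,
\end{equation}
since $[W^{(k)}]$ implies that $z_k$ is visited.

\begin{proposition}
\label{prop:tracer}
For every certificate $W$ and every $F$,
\[
\E\big[A_yF(\sigma);[W]\big]=\E\big[F(\sigma\cup\{X\});[W]\big].
\]
In particular, $\E\big[A_yF(\sigma)-F(\sigma);[W]\big]\geq0$ when $F$ is increasing.
\end{proposition}

\begin{proof}
Fix $z\in V$ and split $[W]$ into two parts.
On $[W]\setminus[W^z]$ site $z$ is empty and we use~\eqref{eq:empty}.
On $[W^z]$ we use Lemma~\ref{lem:key}(ii).
Adding the two contributions,
\begin{equation}
\label{eq:onestep}
\begin{aligned}
\E\big[A_zF(\sigma);[W]\big]
={}& s\,\E\big[F(\sigma\cup\{z\});[W]\setminus[W^z]\big]\\
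&+s\,\E\big[\bar A_zF(\sigma);[W^z]\big]
+(1-s)\,\E\big[\bar A_zF(\sigma);[W]\big].
\end{aligned}
\end{equation}
The three terms describe one step of the tracer at~$z$.
It makes an attempt and settles, or it makes an attempt that is overruled and then jumps, or it jumps without an attempt.

The last two terms are averages of expressions of the same form as the left-hand side, with certificates $W^z$ and~$W$.
So we can iterate~\eqref{eq:onestep} along the walk, using $A_\partial F=F$ when it reaches the sink.
After $n$ iterations we obtain the expectation of $F(\sigma\cup\{X\})$ on the event that $[W]$ occurs and the tracer has settled or reached~$\partial$ within $n$ steps.
The remainder is at most $\max|F|\cdot\Pb[Y_n\neq\partial]$, which tends to zero.
\end{proof}

Theorem~\ref{thm:tracer} follows by taking the trivial certificate and using~\eqref{eq:abelian}.

\section{Distinct jump kernels}
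\label{sec:kernels}

Write $\preceq$ for stochastic domination of random sets, and $\Stab_p$ for stabilization with kernel~$p$.
The next result contains the monotonicity in the initial condition and in the domain.

\begin{theorem}
\label{thm:monotone}
Let $p\leq p'$ be kernels on a finite set~$V$, and let $\eta\leq\eta'$ be active configurations.
Suppose that $p$ is dissipative, and that the system with kernel~$p'$ started from~$\eta'$ terminates almost surely.
Then
\[
\Stab_p(\eta)\preceq\Stab_{p'}(\eta').
\]
\end{theorem}

By Theorem~\ref{thm:tracer} we may assume $\eta=\eta'$.
The idea is to raise the kernel continuously.
To first order this revives one killed particle, and the existence of that particle is a certified event.

\begin{proof}
Let $p_t=(1-t)p+tp'$, which is dissipative for $t<1$.
Fix an increasing~$F$ and let $f(t)=\E F(\Stab_{p_t}(\eta))$.

We construct these systems together.
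Sample instructions for~$p'$, and give each instruction at~$x$ with destination $y\in V$ an independent \emph{threshold}.
It equals~$0$ with probability $p(x,y)/p'(x,y)$ and is otherwise uniform on $(0,1)$.
In system~$t$ the jump to~$y$ takes place if the threshold is at most~$t$.
Otherwise the particle is sent to~$\partial$, and we label the instruction as \emph{blocked towards~$y$}.
System~$t$ has kernel~$p_t$.

For fixed $t\in[0,1]$, system~$t$ almost surely uses finitely many instructions, none of which has a positive threshold equal to~$t$.
So its outcome is unchanged by a small enough change of~$t$, and $f$ is continuous on $[0,1]$.
For the same reason, the addition operators $A^t_y$ of~$p_t$ are continuous on $[0,1)$.

Fix $t<1$.
Let $\sigma$ be the final configuration of system~$t$, and let $N_y$ be the number of instructions blocked towards~$y$ that it executes.
Each of them kills a particle, so $\sum_yN_y\leq\sum_x\eta(x)$.
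Given the history of system~$t$, their thresholds are independent and uniform on $(t,1)$.

The topplings of system~$t$ are also legal in system $t+\varepsilon$.
After performing them, the configuration of the latter is $\sigma$ plus an active particle at~$y$ for each executed instruction that is blocked towards~$y$ and has threshold at most $t+\varepsilon$.
Two or more such particles appear with probability $O(\varepsilon^2)$.
By Lemma~\ref{lem:restart},
\[
f(t+\varepsilon)-f(t)=\frac{\varepsilon}{1-t}\sum_{y\in V}\E\big[N_y\big(A^{t+\varepsilon}_yF(\sigma)-F(\sigma)\big)\big]+O(\varepsilon^2).
\]
Hence the right derivative of $f$ at~$t$ exists and equals
\[
\frac1{1-t}\sum_{y\in V}\sum_{j\geq1}\E\big[A^t_yF(\sigma)-F(\sigma);\,N_y\geq j\big].
\]
In system~$t$, the event $\{N_y\geq j\}$ is certified by
\[
W_m=\{m\text{ is reachable, and at least $j$ instructions below $m$ are blocked towards }y\}.
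\]
By Proposition~\ref{prop:tracer} every term in the sum is nonnegative.
A continuous function with nonnegative right derivative is nondecreasing, so $f(0)\leq f(1)$.
\end{proof}

\section{The critical state on general graphs}
\label{sec:critical}

Let $G$ be a countably infinite set and $p$ an irreducible stochastic kernel on~$G$, with Green function $g(x,y)=\sum_{n\geq0}p^n(x,y)\leq\infty$.
The restriction of~$p$ to a finite set~$V$ is dissipative.
Let $\sigma_V(\eta)$ be the stabilization of $\eta\I_V$ with this kernel, so that $\sigma_V(\I)$ has law~$\pi_V$.
We use the same instructions on~$G$ for all~$V$.
Convergence of laws is local, that is, weak convergence on $\{0,1\}^G$.

\begin{theorem}
\label{thm:critical}
For every $\eta:G\to\N_0$, the law of $\sigma_V(\eta)$ converges as $V\uparrow G$ to a measure~$\mu^\eta$, which does not depend on the exhaustion.
In particular, $\pi_V$ converges to a measure~$\pi$.
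Moreover:
\begin{enumerate}
\item[(a)] If $\eta\leq\eta'$, then $\mu^\eta\preceq\mu^{\eta'}\preceq\pi$.
\item[(b)] For every $x\in G$, $\mu^{n\delta_x}\to\pi$ as $n\to\infty$.
\item[(c)] Add an active particle at~$x$ to a sleeping configuration with law~$\pi$.
The expected number of jumps out of~$y$ in the resulting avalanche is $g(x,y)$.
If $p$ is transient, the configuration left by the avalanche has law~$\pi$.
\end{enumerate}
\end{theorem}

In infinite volume, the odometer~$u$ is defined as the supremum of the odometers of finite legal sequences.
It is the increasing limit of the finite-volume odometers.
The number of arrivals at a site~$y$ also increases with the volume, and it is at most $u(y)+1$.
So if $u$ is finite everywhere, $\sigma_V(\eta)$ converges almost surely, and $\mu^\eta$ is the law of the absorbing state.
Part~(c) is the analogue of Dhar's formula~\cite{Dhar}.
It shows that avalanches under~$\pi$ have infinite mean size.

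\subsection{The infinite-volume limit}

Let $V\subseteq V'$ and $\eta\leq\eta'$.
Apply Theorem~\ref{thm:monotone} on~$V'$ to the kernels $p\I_{V\times V}\leq p\I_{V'\times V'}$.
This gives
\begin{equation}
\label{eq:domain}
\sigma_V(\eta)\preceq\sigma_{V'}(\eta').
\end{equation}
For each finite~$K$, the probability $\Pb[K\subseteq\sigma_V(\eta)]$ is thus increasing in~$V$ and has a limit.
These probabilities determine the finite-dimensional distributions, so $\mu^\eta$ exists.
Since $\sigma_V(\eta')\preceq\sigma_V(\eta'+\I)$ and the latter has law~$\pi_V$, part~(a) follows.

\subsection{The point source}

Fix a finite set~$Q$.
Choose a finite $V\supseteq Q\cup\{x\}$ such that the walk can go from~$x$ to each site of~$Q$ without leaving~$V$.
Keep one of the $n$ particles at~$x$, and move the others one at a time until they find an empty site or leave~$V$.
These topplings are legal whatever the flags, and the resulting configuration~$\eta'$ is active.

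As long as $Q$ has an empty site, each particle stops in~$V$ with probability bounded away from zero.
At most $|V|$ particles can stop, so $\Pb[\eta'\geq\I_Q]\to1$ as $n\to\infty$.
By Lemma~\ref{lem:restart}, \eqref{eq:domain} and part~(a), for every finite~$K$,
\[
\pi_Q[K\subseteq\sigma]
\leq\liminf_{n}\mu^{n\delta_x}[K\subseteq\sigma]
\leq\limsup_{n}\mu^{n\delta_x}[K\subseteq\sigma]
\leq\pi[K\subseteq\sigma].
\]
Letting $Q\uparrow G$ proves~(b).

\subsection{Avalanches}

Let $V_n\uparrow G$ with $x\in V_1$.
By~\eqref{eq:domain} and Strassen's theorem~\cite{Strassen}, there are random sets $\sigma_1\subseteq\sigma_2\subseteq\cdots$ with laws~$\pi_{V_n}$.
Their union $\sigma$ has law~$\pi$.
Using new instructions, let $u_n$ be the odometer of $\sigma_n+\delta_x$ in~$V_n$, and let $u$ be that of $\sigma+\delta_x$ in~$G$.
Adding sleeping particles keeps legal sequences legal, and the legality of a finite sequence involves only finitely many sites.
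Hence $u_n\uparrow u$.

The stabilization of $\sigma_n+\delta_x$ again has law~$\pi_{V_n}$, and each destination is independent of the event that it is used.
Counting particles at $y\in V_n$ therefore gives
\[
\E u_n(y)=\delta_x(y)+\sum_{w\in V_n}\E u_n(w)\,p(w,y).
\]
So $\E u_n(y)$ is the Green function of the walk killed outside~$V_n$, and $\E u(y)=g(x,y)$ by monotone convergence.

If $p$ is transient, then $u$ is finite.
The initial occupation of each site and the numbers of arrivals and departures there are eventually constant in~$n$.
The configuration left by the avalanche is thus an almost sure limit of configurations with laws~$\pi_{V_n}$.
This proves~(c).

\section{The conservative system on the lattice}
\label{sec:lattice}

Now let $G=\Z^d$, with origin~$\oo$, and let $p$ be irreducible and translation invariant.
We need one fact about the continuous-time dynamics~\cite{RS,Rolla}: for i.i.d.\ Poisson initial conditions,
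\begin{equation}
\label{eq:fixation}
\Pb[\text{the system fixates}]=\Pb[u(\oo)<\infty]\in\{0,1\}.
\end{equation}
The critical density $\zeta_c$ is the supremum of the Poisson densities at which the system fixates.
For a finite set~$K$, let $\|\mu-\nu\|_K$ be the total variation distance between the laws of $\sigma\cap K$ under $\mu$ and~$\nu$.

\begin{theorem}
\label{thm:lattice}
Let $d\geq1$ and $\lambda\in(0,\infty)$.
The measure $\pi$ is translation invariant and mixing, and $\pi[\oo\in\sigma]=\zeta_c$.
Moreover:
\begin{enumerate}
\item[(a)] Let $\eta$ be a translation-invariant ergodic active configuration with density $\zeta<\infty$, and let $\mu=\E\mu^\eta$.
Then $\mu\preceq\pi$ and $\mu[\oo\in\sigma]=\min\{\zeta,\zeta_c\}$.
Consequently, for every finite~$K$,
\[
\|\mu-\pi\|_K\leq|K|\,(\zeta_c-\zeta)^+ .
\]
\item[(b)] Place $N_L\leq L^d$ active particles independently and uniformly on the torus $(\Z/L\Z)^d$, and stabilize.
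If $N_L/L^d\to\zeta_c$, the law of the final configuration converges to~$\pi$.
\end{enumerate}
\end{theorem}

For $\zeta<\zeta_c$ the system in~(a) fixates~\cite{RSZ}, so $\mu$ is the law of its absorbing state.
The proof rests on the fact that two ordered laws with nearly equal densities are nearly equal.
Indeed, if $\mu\preceq\nu$, a monotone coupling gives
\begin{equation}
\label{eq:tv}
\|\mu-\nu\|_K\leq\sum_{x\in K}\big(\nu[x\in\sigma]-\mu[x\in\sigma]\big).
\end{equation}
So the main task is to compute densities.

\subsection{Never-visited sites}

The measure $\pi$ is translation invariant because it does not depend on the exhaustion.
Let $\zeta_*=\pi[\oo\in\sigma]$, and note that $\zeta_*\geq\pi_{\{\oo\}}[\oo\in\sigma]\geq s>0$.
For a translation-invariant $\eta$ with density~$\zeta$, let $D(\eta)=\E\mu^\eta[\oo\in\sigma]$.

Write $Q_n=\{-n,\dots,n\}^d$.
If $x+Q_k\subseteq Q_n$, then by~\eqref{eq:domain}
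\[
\Pb[\oo\in\sigma_{Q_k}(\eta)]\leq\Pb[x\in\sigma_{Q_n}(\eta)]\leq D(\eta).
\]
Averaging over~$x$, and then using Theorem~\ref{thm:critical}(a), we get
\begin{equation}
\label{eq:density}
D(\eta)=\lim_{n\to\infty}\frac{\E|\sigma_{Q_n}(\eta)|}{|Q_n|}\leq\min\{\zeta,\zeta_*\}.
\end{equation}

Let $H=H(\eta)$ be the set of sites that are not visited by~$\eta$ in~$\Z^d$.
It decreases when $\eta$ increases.
The next two propositions assume that $\eta$ is ergodic with density $\zeta<\infty$.
Then $H$ is ergodic too, being a translation-covariant function of~$\eta$ and of an independent i.i.d.\ field.

\begin{proposition}
\label{prop:holes}
If $\Pb[\oo\in H]>0$, then $D(\eta)=\zeta$.
\end{proposition}

\begin{proposition}
\label{prop:noholes}
If $\Pb[\oo\in H]=0$, then $\zeta\geq\zeta_*$.
\end{proposition}

The first is a form of mass conservation under fixation, compare~\cite{AG}.
The proofs use the Choquet--Deny theorem~\cite{CD}, which says that bounded $p$-harmonic functions on~$\Z^d$ are constant.
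We also use the following lemma, which for symmetric kernels is~\cite[Lemma~6]{CRS}.

\begin{lemma}
\label{lem:hit}
A $p$-walk independent of an ergodic random set of positive density almost surely visits that set infinitely often.
\end{lemma}
\begin{proof}
See Appendix~\ref{sec:appendix}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:holes}]
Let $r_k(x)$ be the conditional probability, given~$\eta$, that an independent marked walk from~$x$ makes an attempt in~$H$ before leaving $x+Q_k$.
By Lemma~\ref{lem:hit}, $r_k(\oo)\uparrow1$ almost surely.

Condition on~$\eta$ and build $\eta\I_{Q_n}$ from the empty configuration, one particle at a time.
By Theorem~\ref{thm:tracer}, each addition increases the expected size of the final configuration in~$Q_n$ by $\Pb[X\neq\partial]$.
No intermediate configuration visits~$H$.
So by~\eqref{eq:settles}, for a particle added at~$x$ with $x+Q_k\subseteq Q_n$, the increase is at least $r_k(x)$.
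Hence
\[
\E|\sigma_{Q_n}(\eta)|\geq|Q_{n-k}|\cdot\E[\eta(\oo)\,r_k(\oo)].
\]
Let $n\to\infty$ and then $k\to\infty$, and use~\eqref{eq:density}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:noholes}]
For almost every $\eta$, the set $H$ is almost surely empty.
Fix such an~$\eta$, and let $F(\sigma)=\I_{\{\oo\in\sigma\}}$.

Let $\eta'\geq\eta$ and let $V\ni z$ be finite.
For the trivial certificate, $[W^z]$ is the event that $z$ is visited.
So \eqref{eq:onestep} and~\eqref{eq:abelian} give
\[
\Big|\E F\big(\sigma_V(\eta'+\delta_z)\big)-\sum_{y\in\Z^d}p(z,y)\,\E F\big(\sigma_V(\eta'+\delta_y)\big)\Big|
\leq\Pb[z\text{ is not visited by $\eta'$ in }V].
\]
The right-hand side tends to zero as $V\uparrow\Z^d$, since $H(\eta')\subseteq H(\eta)$.
Therefore, for every~$n$, the function
\[
\varphi(y_1,\dots,y_n)=\mu^{\eta+\delta_{y_1}+\dots+\delta_{y_n}}[\oo\in\sigma]
\]
is $p$-harmonic in each variable.
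It is bounded, hence constant.

Take a finite set~$Q$ and $n=|Q|$.
Evaluating $\varphi$ at an enumeration of~$Q$ and using~\eqref{eq:domain}, we see that the constant is at least $\pi_Q[\oo\in\sigma]$.
Now let $\tilde\eta$ be $\eta$ plus an independent i.i.d.\ Poisson field of density $\varepsilon>0$.
That field has at least $n$ particles, so by Theorem~\ref{thm:critical}(a) and~\eqref{eq:density},
\[
\pi_Q[\oo\in\sigma]\leq D(\tilde\eta)\leq\zeta+\varepsilon .
\]
Let $Q\uparrow\Z^d$ and $\varepsilon\downarrow0$.
\end{proof}

\subsection{The critical density}

Let $\eta$ be ergodic with density~$\zeta$.
If $\zeta<\zeta_*$, the two propositions give $\Pb[\oo\in H]>0$ and $D(\eta)=\zeta$.
If $\zeta\geq\zeta_*$, delete particles independently to obtain an ergodic configuration with any given density $\zeta'<\zeta_*$.
By monotonicity $D(\eta)\geq\zeta'$.
Together with~\eqref{eq:density}, in all cases
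\begin{equation}
\label{eq:min}
D(\eta)=\min\{\zeta,\zeta_*\}.
\end{equation}

We now show that $\zeta_*=\zeta_c$.
Let $\eta$ be i.i.d.\ Poisson with density~$\zeta$.
If $\zeta<\zeta_*$, then $\Pb[u(\oo)=0]\geq\Pb[\oo\in H]>0$, and the system fixates by~\eqref{eq:fixation}.
Thus $\zeta_c\geq\zeta_*$.

Conversely, suppose that the system fixates.
The number of arrivals at~$\oo$ along legal sequences is at most $u(\oo)+1<\infty$, so its maximum is attained by a finite legal sequence.
Hence there are a deterministic, finitely supported odometer~$m$ and a finite set~$K$, containing $\oo$ and the support of~$m$, such that the following holds with positive probability:
$m$ is reachable, all instructions below~$m$ have destinations in~$K$, and no legal continuation from~$m$ sends a particle to~$\oo$.

On this event $\eta_m\geq\eta\I_{K^c}$.
So $\eta\I_{K^c}$ does not visit~$\oo$ when it is run with the instructions shifted by~$m$.
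Since $m$ is deterministic, the shifted instructions have the original law and are independent of~$\eta$.
Therefore $\Pb[\oo\in H(\eta\I_{K^c})]>0$.
This event is independent of $\{\eta=0\text{ on }K\}$, which has positive probability, and so $\Pb[\oo\in H(\eta)]>0$.
Proposition~\ref{prop:holes} and~\eqref{eq:density} give $\zeta=D(\eta)\leq\zeta_*$.
Thus $\zeta_c=\zeta_*$.

Part~(a) of Theorem~\ref{thm:lattice} now follows from Theorem~\ref{thm:critical}(a), \eqref{eq:min} and~\eqref{eq:tv}.

\subsection{Mixing and the torus}

Fix a finite~$K$ and a box $Q\supseteq K$, and let $\varepsilon_Q=\sum_{y\in K}(\zeta_c-\pi_Q[y\in\sigma])$.
Take $x$ so large that $Q$ and $Q+x$ are disjoint.
If we suppress the jumps between the two boxes, they evolve independently.
Theorem~\ref{thm:monotone} thus gives $\pi_Q\otimes\pi_{Q+x}\preceq\pi$.
By~\eqref{eq:tv}, under~$\pi$ the joint law of $\sigma\cap K$ and $\sigma\cap(K+x)$ is within $4\varepsilon_Q$ of the product of its marginals, in total variation.
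Since $\varepsilon_Q\to0$ as $Q\uparrow\Z^d$, the measure $\pi$ is mixing.

It remains to prove~(b).
On the torus we use the projection of~$p$, which is irreducible.
The system terminates almost surely.
Indeed, from any configuration we can topple sites with two or more particles until every particle is alone, and then all of them fall asleep with probability at least~$s^{N_L}$.

Let $\nu$ be a subsequential local limit of the final laws.
By translation invariance and conservation of particles, $\nu[x\in\sigma]=\zeta_c$ for every~$x$.
Fix a box~$Q$.
For large~$L$ it embeds in the torus, and $p\I_{Q\times Q}$ is dominated by the torus kernel.
The initial configuration on~$Q$ converges in total variation to an i.i.d.\ Poisson field~$\eta$ of density~$\zeta_c$.
By Theorem~\ref{thm:monotone}, $\nu$ dominates the law of $\sigma_Q(\eta)$.

Letting $Q\uparrow\Z^d$ and using part~(a), we get $\nu\succeq\E\mu^\eta=\pi$.
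The two measures have the same density, so $\nu=\pi$ by~\eqref{eq:tv}.
This completes the proof of Theorem~\ref{thm:lattice}.

\appendix
\section{Postponed proofs}
\label{sec:appendix}

Lemmas~\ref{lem:least}--\ref{lem:add} are standard, see~\cite{RS,Rolla,LL}.
We include proofs in the present notation.

\begin{proof}[Proof of Lemma~\ref{lem:least}]
Suppose $m\not\leq w$, and take a legal sequence leading to~$m$.
Its first toppling to exceed~$w$ occurs at a site~$x$, from an odometer $m'\leq w$ with $m'(x)=w(x)$.
Site $x$ is unstable at~$m'$, hence at~$w$ by~\eqref{eq:outside}.
Since $m(x)>w(x)$, this contradicts the assumption.

Now let $p$ be dissipative.
Move the particles to~$\partial$ one at a time, following the destinations and ignoring the flags.
Each particle performs a $p$-walk, so this produces an almost surely finite odometer~$w$ with $\xi_w=0$.
All sites are stable at~$w$, so every reachable odometer is at most~$w$.
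Hence every legal sequence extends to a finite maximal one, at the end of which all sites are stable.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:restart}]
Let $m$ be the odometer at the stopping time, and shift the instructions by~$m$.
Given what has been read, the unread variables are independent and have their original laws.
The only variables that are known but not yet used are flags equal to~$1$ at occupied sites.
If such a site holds one particle, the flag encodes that the particle is asleep.
If it holds more, the flag has no effect.
The legal continuations from~$m$ are therefore the legal sequences of~$\xi'$ with new instructions, and by Lemma~\ref{lem:least} the maximal ones end at~$u$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:add}]
Topplings that are legal for~$\xi$ are legal for $\xi+\delta_y$.
So we may first stabilize~$\xi$, reaching the configuration $\Stab(\xi)+\delta_y$, and then apply Lemma~\ref{lem:restart}.
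This gives~\eqref{eq:abelian}.

For~\eqref{eq:empty}, read the flag at~$z$.
With probability~$s$ it is~$1$ and the configuration is stable.
Otherwise the added particle jumps to a site with law $p(z,\cdot)$.

For~\eqref{eq:occupied}, the configuration $\xi+\delta_z$ has at least two particles at~$z$, so it is legal to topple~$z$.
This leads to $\xi+\delta_y$ with probability $p(z,y)$, and we conclude by Lemma~\ref{lem:restart} and~\eqref{eq:abelian}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hit}]
Call the set~$H$.
Given~$H$, the probability that the walk from~$x$ visits $H$ infinitely often is a bounded $p$-harmonic function of~$x$.
It is therefore constant in~$x$, and by L\'evy's zero-one law the constant is $0$ or~$1$.
This constant is a translation-invariant function of~$H$, so by ergodicity it is deterministic.
Its expectation is at least $\limsup_n\Pb[Y_n\in H]=\Pb[\oo\in H]>0$, so it equals~$1$.
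\end{proof}

\end{document}
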